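\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{setup}[lemma]{Setup}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dto}{\dashrightarrow}

\begin{document}

\title{A polynomial bound for the Sarkisov program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every birational map between Mori fibre spaces is a composition of elementary maps, called Sarkisov links. We prove that in dimension three the number of links can be bounded by a polynomial in the degree of the map. In particular, there are absolute constants $C$ and $c$ such that every Cremona transformation of $\P^3$ of degree $d$, and every birational map $(\P^1)^3\dto\P^3$ of degree at most $d$ in each factor, is a composition of at most $Cd^{\,c}$ links. No assumption is made on the base locus. In every higher dimension we obtain a polynomial bound for all the links except those which only perform a small modification of the base.
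\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation}
Birational maps of threefolds have been classified only in very low degree. Pan, Ronga and Vust treated the quadratic transformations of $\P^3$ \cite{PRV}. Bus\'e, Gonz\'alez-Maz\'on and Schicho treated the tri-linear maps $(\P^1)^3\dto\P^3$ \cite{BGS}, by writing each of them as a map onto a variety of minimal degree followed by a projection. It is natural to ask for a short factorization into simple pieces in every degree.

By a theorem of Hudson and Pan, the Cremona group of $\P^3$ is not generated by maps of bounded degree \cite{Pan}. The pieces that work in general are the Sarkisov links. They are also the basis of the proof that Cremona groups of rank at least three are not simple \cite{BLZ}. The question addressed in this paper is how many links a map of degree $d$ requires.

\subsection*{Previous works and context}
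The existence of a factorization into links was proved by Corti in dimension three \cite{Cor}, and by Hacon and McKernan in all dimensions \cite{HM}. Other versions are given in \cite{BM,He,Liu}. These proofs obtain termination from an ascending chain condition or from the finiteness of minimal models, and they give no estimate of the length. For surfaces, lengths of factorizations are studied in \cite{BF,Vik}. Effective bounds for a single run of the minimal model program in low dimension can be found in \cite{HLZ}. We know of no earlier polynomial bound for the number of links in dimension at least three.

Our proof uses several known constructions. The links come from Liu's Sarkisov program with double scaling \cite{Liu}. We combine it with Corti's choice of extraction \cite{Cor}, so that all the varieties remain terminal. As in \cite{Cor,BM}, the boundedness of Fano varieties limits how often the degree of the map on a fibre can drop. The main point is to count the links between two such drops. We show that each link which starts with an extraction removes an element from a set of divisors on one fixed model, and that this set never grows.

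To bound the size of that model, we keep track of the numbers in the method of Abramovich--de Jong \cite{AdJ} and Bogomolov--Pantev \cite{BP}. The known bounds for Hironaka's algorithm \cite{BGMW} are far too large for this purpose. We also borrow from cell decomposition the device of adjoining all the derivatives of a polynomial, which goes back to Thom and Cohen \cite{Coh}. Polynomial bounds for a non-birational analogue of resolution were obtained by Binyamini and Novikov \cite{BN}.

\subsection*{Organization of the paper}
In \S\ref{s:prelim} we define the degree of a birational map between Mori fibre spaces and state the results that we quote. In \S\ref{s:fact} we construct the factorization and count its links. Our first main result, Theorem \ref{t:count}, implies that a Cremona transformation of $\P^3$ of degree $d$ which is resolved by $r\ge1$ smooth blow-ups needs only $O(dr)$ links. In \S\ref{s:model} we bound the Picard number of a terminal model of the graph. Our second main result is Theorem \ref{t:main} in \S\ref{s:main}. It states that a birational map of degree $D$ in dimension $n$ has a factorization in which at most
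$$C(n)\,D^{(12n+6)4^n}$$
links are not small. Small links do not exist for $n\le3$, so for threefolds this bounds the whole length. For $n\ge4$ we do not bound the number of small links.

\section{Preliminaries}\label{s:prelim}

We work over $\C$, in dimension $n\ge2$, with the terminology of \cite{KM}. The discrepancy of a divisor $F$ over a pair $(X,\Theta)$ is $a(F,X,\Theta)$. The pair is canonical (resp.\ terminal) if $a(F,X,\Theta)\ge0$ (resp.\ $>0$) for every exceptional $F$. We write $\ord_F G$ for the coefficient of $F$ in the pull-back of an $\R$-Cartier divisor $G$. A \emph{birational contraction} is a birational map whose inverse contracts no divisor.

\subsection{Mori fibre spaces and Sarkisov links}
A \emph{Mori fibre space} $X/S$ is a surjective morphism $X\to S$ of normal projective varieties, with connected fibres of positive dimension, such that $X$ is $\Q$-factorial and terminal, $\rho(X/S)=1$, and $-K_X$ is ample over $S$.

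A \emph{Sarkisov link} from $X/S$ to $X^+/S^+$ consists of contractions $S\to T\leftarrow S^+$ and maps
$$X\longleftarrow Z\dto Z^+\longrightarrow X^+$$
over $T$. Here $Z$ and $Z^+$ are $\Q$-factorial and terminal, with Picard number two over $T$, and $Z\dto Z^+$ is a possibly empty sequence of log flips. Each outer arrow is the identity or an extremal divisorial contraction. The link has type I if only the left arrow is divisorial, type II if both are, type III if only the right one is, and type IV if neither is.

A link is \emph{small} if it has type IV and both $S\to T$ and $S^+\to T$ are small birational contractions. This is type $\mathrm{IV}_s$ in \cite{HM}. A small link is an isomorphism in codimension one, both on the total spaces and on the bases. It requires $\dim S\ge3$, hence $n\ge4$. Isomorphisms of Mori fibre spaces are allowed in a factorization and are not counted.

\subsection{The degree of a birational map}\label{ss:degree}
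A \emph{polarization} of $X/S$ is a pair $(H,A)$, where $H$ is very ample on $X$ and $A$ is the pull-back of a very ample divisor on $S$. We take $A=0$ if $S$ is a point.

Let $\phi:X_0\dto X'$ be a birational map between Mori fibre spaces $X_0/S_0$ and $X'/S'$, polarized by $(H,A)$ and $(H',A')$. Let $\Gamma$ be the normalization of its graph. The \emph{degree} of $\phi$ is the intersection number on $\Gamma$
$$D=(H+A+H'+A')^n .$$
It is the degree of the graph in a projective embedding of $X_0\times X'$, and $D\ge2$.

\subsection{The minimal model program}
We use the following results, where all the varieties are projective.
\begin{enumerate}
\item[(M1)] On a terminal $n$-fold, every $K$-negative extremal ray contains a curve $C$ with $-K\cdot C\le2n$. If $(X,\Theta)$ is klt and $-(K_X+\Theta)$ is ample for a contraction $X\to T$, then $\overline{NE}(X/T)$ is a rational polyhedral cone whose faces can all be contracted. In that case, a $\Q$-Cartier divisor which is nef over $T$ is semiample over $T$, and one which is numerically trivial over $T$ is $\Q$-linearly a pull-back \cite[Theorems 3.7, 3.24, 3.25]{KM}.
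\item[(M2)] If $f$ is a birational morphism, $-G$ is $f$-nef and $f_*G\ge0$, then $G\ge0$ \cite[Lemma 3.39]{KM}.
\item[(M3)] Let $(X,\Theta)$ be $\Q$-factorial and klt. If $\Theta$ is big over $T$, then the $(K_X+\Theta)$-program with scaling over $T$ terminates, and $K_X+\Theta$ is semiample over $T$ if it is nef over $T$. Every finite set of exceptional divisors of discrepancy at most $0$ is the set of exceptional divisors of a birational morphism to $X$ from a $\Q$-factorial variety \cite[Corollaries 1.4.2, 1.4.3, 3.9.2]{BCHM}.
\item[(M4)] If $\Theta$ varies in a compact rational polytope of big klt boundaries on a $\Q$-factorial variety $Y$, then only finitely many birational contractions of $Y$ are weak log canonical models of some $(Y,\Theta)$ \cite[Theorem E, Lemma 3.7.5]{BCHM}.
\item[(M5)] Terminal Fano varieties of dimension at most $n$ form a bounded family \cite{Bir}. Hence there is an integer $\kappa=\kappa(n)$ such that each of them has a very ample divisor whose complete intersection curves $C$ satisfy $-K\cdot C\le\kappa$.
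\end{enumerate}
All minimal model programs below are run with scaling.

\begin{lemma}\label{l:terminal}
Let $Z$ be $\Q$-factorial and terminal, and let $(Z,\Theta)$ be klt and canonical. Let $Z\dto Z^+$ be a $(K_Z+\Theta)$-negative flip or divisorial contraction which contracts no component of $\Theta$. Then $Z^+$ is terminal and $(Z^+,\Theta^+)$ is canonical.
\end{lemma}

\begin{proof}
Let $F$ be exceptional over $Z^+$. By \cite[Lemma 3.38]{KM},
$$a(F,Z^+)\ge a(F,Z^+,\Theta^+)\ge a(F,Z,\Theta)\ge0 .$$
The middle inequality is strict unless the map is an isomorphism at the generic point of the centre of $F$. In that case $a(F,Z^+)=a(F,Z)>0$.
\end{proof}

\subsection{Toroidal embeddings}\label{ss:toroidal}
An open subset $U$ of a normal variety $B$ is a \emph{toroidal embedding} \cite{KKMS} if, analytically near each $b\in B$, the variety $B$ is the product of a polydisc and an affine toric variety at its fixed point, with $U$ given by the torus. Let $\sigma_b$ be the cone of that toric variety. The \emph{strata} are the connected components of the loci where $\dim\sigma_b$ is constant.

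Each $v\in\sigma_b$ defines a monomial valuation on the local ring at $b$. A rational function which is invertible on $U$ is locally a unit times a monomial, so its value is linear in $v$. The pair $(B,B\setminus U)$ is log canonical, and the divisors of discrepancy $-1$ are those given locally by primitive lattice points of the cones.

We also use Abhyankar's lemma. The normalization of $B$ in a finite \'etale cover of $U$ is toroidal, and it is obtained locally by passing to a sublattice of finite index. If the cover is Galois, the stabilizer of a point acts on its chart through a finite subgroup of the torus. These statements hold because the local fundamental group of $U$ at $b$ is the lattice of $\sigma_b$.

\section{Factorization of birational maps}\label{s:fact}

\subsection{Admissible models}

\begin{setup}\label{setup}
Let $\phi:X_0\dto X'$ be as in \S\ref{ss:degree}. Let $Y$ be any projective $\Q$-factorial terminal variety with birational morphisms $p:Y\to X_0$ and $p':Y\to X'$ such that $\phi=p'\circ p^{-1}$.

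Define $\tau\in\Q_{>0}$ by requiring that $K_{X_0}+\tau H$ be numerically trivial over $S_0$. An extremal ray on which this divisor is negative is not contracted to $S_0$. By (M1) it contains a curve $C$ with $-K_{X_0}\cdot C\le2n$, and $A\cdot C\ge1$. Hence $K_{X_0}+\tau H+2nA$ is nef, and adding $A$ gives the pull-back of an ample divisor on $S_0$. Define $\tau'$ in the same way for $X'/S'$.

For a large and divisible integer $q$, choose
$$M_0\sim_\Q p^*\big(\tau H+(2n+1)A\big),\qquad M_1\sim_\Q p'^*\big(\tau'H'+(2n+1)A'\big),$$
each equal to $1/q$ times a general member of the free linear system given by the $q$-th multiple. The $M_i$ are nef and big, and have irreducible support. The pairs $(Y,M_0+M_1)$, $(X_0,p_*M_0)$ and $(X',p'_*M_1)$ are terminal.
\end{setup}

Let $Y\dto X$ be a birational contraction. We write $G_X$ for the push-forward of a divisor $G$. Being big, the $M_i$ are not contracted. If $X/S$ is a Mori fibre space, a \emph{test curve} is a general complete intersection curve $C$ in a general fibre. It avoids any given subset of codimension two in $X$. Thus it lies in a smooth open set common to $X$ and $Y$, and we regard it as a curve on both. We set
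$$\lambda=\frac{M_1\cdot C}{M_0\cdot C},\qquad \mu=\frac{M_1\cdot C}{-K_X\cdot C},\qquad \delta=M_1-\lambda M_0 .$$
The numbers $\lambda,\mu$ are positive, rational and independent of $C$, and $\delta_X$ is numerically trivial over $S$. Since $K_Y+M_1$ is pseudo-effective, we have $\mu\ge1$.

Let $s,t\in[0,1]$ and $\Delta=sM_0+tM_1$. We say that $(X/S,s,t)$ is an \emph{admissible model} if $Y\dto X$ is a birational contraction and:
\begin{enumerate}
\item[(A1)] $K_X+\Delta_X$ is nef, and numerically trivial over $S$;
\item[(A2)] $(X,\Delta_X)$ is canonical.
\end{enumerate}
For instance, $(X_0/S_0,1,0)$ and $(X'/S',0,1)$ are admissible. Condition (A1) gives
\begin{equation}\label{eq:mu}
\frac1\mu=t+\frac s\lambda .
\end{equation}
We call a divisor \emph{crepant} for a canonical pair if it is exceptional and has discrepancy $0$.

\begin{lemma}\label{l:crepant}
If $(X/S,s,t)$ is admissible, then $X$ is a weak log canonical model of $(Y,\Delta)$. Every crepant divisor of $(X,\Delta_X)$ is a divisor on $Y$.
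\end{lemma}

\begin{proof}
Take a common resolution $f:V\to Y$, $g:V\to X$, and set
$$G=f^*(K_Y+\Delta)-g^*(K_X+\Delta_X).$$
Then $-G$ is $f$-nef by (A1), and $f_*G\ge0$ by (A2). By (M2) we get $G\ge0$, which is the first claim. It means that $a(F,X,\Delta_X)\ge a(F,Y,\Delta)$ for all $F$. The second claim follows because $(Y,\Delta)$ is terminal.
\end{proof}

The next lemma is a form of the Noether--Fano criterion.

\begin{lemma}\label{l:end}
If $(X/S,0,t)$ is admissible, then $X\dto X'$ is an isomorphism of Mori fibre spaces.
\end{lemma}

\begin{proof}
By Lemma \ref{l:crepant}, $K_Y+tM_1$ is pseudo-effective. Intersecting with a test curve of $X'/S'$ gives $t=1$. The argument of Lemma \ref{l:crepant}, applied to $X$ and $X'$ in both orders, shows that the divisors $K+M_1$ of these two varieties have the same pull-back to a common resolution. Therefore $X$ has a morphism to $S'$, which factors through $S$. Since $(X',(M_1)_{X'})$ is terminal, $X'\dto X$ is a birational contraction.

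Suppose that it contracts a prime divisor $E$. By (M1), $E\sim_\Q cK_{X'}$ over $S'$ for some $c\in\Q$. Pushing forward to $X$ and intersecting with a test curve gives $c=0$. So $E$ is the pull-back of a nonzero effective $\Q$-Cartier divisor on $S'$. But the pull-back of that divisor to $X$ is nonzero, a contradiction.

Thus $X\dto X'$ is an isomorphism in codimension one. An ample divisor on $X$ transforms into a big divisor on $X'$, which is ample over $S'$ because $\rho(X'/S')=1$. Hence $X\cong X'$ over $S'$, and then $S\cong S'$.
\end{proof}

\subsection{Construction of the links}
Let $(X/S,s,t)$ be admissible. Replacing $\Delta$ by $\Delta+\varepsilon\delta$ changes $(s,t)$ into $(s-\lambda\varepsilon,\,t+\varepsilon)$. For $0\le\varepsilon\le s/\lambda$ this point stays in $[0,1]^2$, by \eqref{eq:mu}. The values of $\varepsilon$ in this range for which the model remains admissible form a closed interval containing $0$. We say that the model is \emph{maximal} if that interval is $\{0\}$. Any admissible model can be made maximal without changing $X/S$.

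\begin{proposition}\label{p:link}
Let $(X/S,s,t)$ be a maximal admissible model with $s>0$, and let $\lambda$ and $\delta$ be its invariants. There is a Sarkisov link from $X/S$ to some $X^+/S^+$ such that $(X^+/S^+,s,t)$ is admissible and the following hold.
\begin{enumerate}
\item The invariant $\lambda^+$ of $X^+/S^+$ satisfies $\lambda^+\le\lambda$.
\item We have $\ord_F\delta_{X^+}\le\ord_F\delta_X$ for every divisor $F$ over $Y$.
\item If the link has type I or II, the extracted divisor $E$ is a divisor on both $Y$ and $X^+$, and $\ord_E\delta_X>0$.
\item If the link has type IV and $\lambda^+=\lambda$, then it is small, and the inequality in (2) is strict for some $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a log resolution of $(X,(M_0+M_1)_X)$. Since $q$ is large, a boundary close to $\Delta_X$ and supported on $(M_0+M_1)_X$ is canonical exactly when the finitely many exceptional divisors of this resolution have nonnegative discrepancy. Its crepant divisors are then among them. We distinguish two cases.

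\smallskip
\emph{Case 1: some crepant divisor $F$ of $(X,\Delta_X)$ has $\ord_F\delta_X>0$.}
Let $\theta>0$ be the maximum of $\ord_F\delta_X/a(F,X)$ over the crepant divisors. For a small $\varepsilon>0$, put
$$\Theta=(1-\varepsilon\theta)\Delta+\varepsilon\delta .$$
This divisor is effective and big, as $s>0$. For a crepant divisor $F$ of $(X,\Delta_X)$ we have
$$a(F,X,\Theta_X)=\varepsilon\big(\theta\,a(F,X)-\ord_F\delta_X\big)\ge0 .$$
So $(X,\Theta_X)$ is canonical, and its set $\mathcal E$ of crepant divisors is not empty. Each element of $\mathcal E$ is also crepant for $(X,\Delta_X)$, and $\delta_X$ has positive order along it.

By (M3), extract exactly $\mathcal E$ on a $\Q$-factorial variety $Z_0$. The pair $(Z_0,\Theta_{Z_0})$ is terminal, so $Z_0$ is terminal. Run a $K_{Z_0}$-program over $X$. It ends with $X$ itself, because $X$ is terminal and $\Q$-factorial. Its last step is therefore an extremal divisorial contraction $Z\to X$, with $Z$ terminal and with exceptional divisor $E\in\mathcal E$. By Lemma \ref{l:crepant}, $E$ is a divisor on $Y$. Both $K_Z+\Delta_Z$ and $K_Z+\Theta_Z$ are pull-backs from $X$.

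Over $S$ we have $K_X+\Theta_X\equiv-\varepsilon\theta\Delta_X$, so $K_Z+\Theta_Z$ is not pseudo-effective over $S$. Run a $(K_Z+\Theta_Z)$-program over $S$. By Lemma \ref{l:terminal}, all the varieties that occur are terminal. As $\rho(Z/S)=2$, the program consists of flips followed by one of two contractions. One is a Mori fibration $X^+\to S^+$ over $S$, which gives a link of type I. The other is a divisorial contraction onto a Mori fibre space $X^+/S$, which gives a link of type II. By (M1), $K_Z+\Delta_Z$ is $\R$-linearly the pull-back of a nef divisor on $S$. Hence the program does not change the discrepancies of $\Delta$, and the new model is admissible.

Put $m=\ord_E\delta_X>0$. The divisor $\delta_X$ is $\Q$-linearly a pull-back from $S$, and its pull-back to $Z$ is $\delta_Z+mE$. Therefore $\delta_{X^+}+mE_{X^+}$ is $\Q$-linearly the pull-back of the same divisor, and
$$\ord_F\delta_{X^+}+m\ord_FE_{X^+}=\ord_F\delta_X\qquad\text{for all }F.$$
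This proves (2). For a test curve $C^+$ of $X^+/S^+$ we get $\delta\cdot C^+=-mE\cdot C^+\le0$, which is (1).

Suppose that $E$ were contracted on $X^+$. Then $X\dto X^+$ would be an isomorphism in codimension one between two varieties with $-K$ ample over $S$, hence an isomorphism. This is impossible, since contracting $E$ gives $a(E,X^+,\Theta_{X^+})>0=a(E,X,\Theta_X)$. This proves (3).

\smallskip
\emph{Case 2: every crepant divisor $F$ of $(X,\Delta_X)$ has $\ord_F\delta_X\le0$.}
Now $(X,\Delta_X+\varepsilon\delta_X)$ is canonical for all small $\varepsilon>0$. By maximality, $K_X+\Delta_X+\varepsilon\delta_X$ is not nef for any such $\varepsilon$.

By (M3), $K_X+\Delta_X$ is semiample. Let $X\to T_0$ be the contraction that it defines. As $\Delta_X$ is big, it is $\R$-linearly the sum of an ample divisor and a klt boundary, so (M1) applies over $T_0$. If $\delta_X$ were nef over $T_0$, it would be semiample over $T_0$, and $K_X+\Delta_X+\varepsilon\delta_X$ would be nef for small $\varepsilon$. Hence $\delta_X$ takes a negative value on the polyhedral cone $\overline{NE}(X/T_0)$.

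On the other hand, $\delta_X$ vanishes on the extremal ray of $X/S$. So this ray lies in a two-dimensional face whose other ray is $\delta_X$-negative. Let $X\to T$ be the contraction of that face. It factors through $S$. The divisor $-\delta_X$ is $\Q$-linearly the pull-back of a divisor on $S$ which is ample over $T$.

Run a $(K_X+\Delta_X+\varepsilon\delta_X)$-program over $T$. By Lemma \ref{l:terminal}, the varieties remain terminal. Since $K_X+\Delta_X$ comes from $T$, the discrepancies of $\Delta$ do not change, while those of $\Delta+\varepsilon\delta$ do not decrease. This gives (2), with a strict inequality for some $F$ if a flip occurs. After the flips there are three possibilities.
\begin{itemize}
\item There is a divisorial contraction onto some $X^+$. Then $\rho(X^+/T)=1$, and $-K_{X^+}\equiv\Delta_{X^+}$ is ample over $T$. This is a link of type III, with $S^+=T$.
\item There is a $\delta$-negative Mori fibration $X^+\to S^+$. This is a link of type IV, with $\lambda^+<\lambda$.
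\item After at least one flip, $\delta_{X^+}$ is nef over $T$. It is then semiample over $T$ by (M3). Like $\delta_X$, it is neither big nor numerically trivial over $T$. So it defines a Mori fibration $X^+\to S^+$. This is a link of type IV, with $\lambda^+=\lambda$.
\end{itemize}
In each case the new model is admissible. Moreover $-\delta_{X^+}$ is $\Q$-linearly effective over $T$, since $-\delta_X$ is, and this gives (1).

It remains to see that the third link is small. Both $\delta$ and $-\delta$ are $\Q$-linearly effective on the generic fibre over $T$, on either model, so $\delta$ is trivial there. Since $-\delta_X$ and $\delta_{X^+}$ come from relatively ample divisors on $S$ and $S^+$, the maps $S\to T$ and $S^+\to T$ are birational.

Suppose that one of them contracts a divisor. Then $X$ and $X^+$ have a common prime divisor $G$ whose image in $T$ has codimension at least two. On each model, $G$ is the pull-back of an effective divisor on the base, $S$ or $S^+$, which is exceptional over $T$. Both bases have Picard number one over $T$. By (M2), it follows that $-G$ is nef and not numerically trivial over $T$, on both models. On $X$ this gives $G\sim_\Q c\,\delta_X$ over $T$ with $c>0$. The same relation holds on $X^+$, where $\delta_{X^+}$ is nef over $T$. This contradiction proves (4).
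\end{proof}

\subsection{Counting the links}

\begin{theorem}\label{t:count}
In Setup \ref{setup}, let $k$ be a positive integer such that $k\tau'$ is an integer, and let $\mu_0$ be the value of $\mu$ for $X_0/S_0$. Then $\phi$ is a composition of finitely many Sarkisov links, of which at most
$$3\kappa^2\,k\,\mu_0\,\rho(Y)$$
are not small. For a Cremona transformation of $\P^n$ given by coprime forms of degree $d$, this bound is $3\kappa^2d\,\rho(Y)$.
\end{theorem}

\begin{proof}
Start from $(X_0/S_0,1,0)$ and make the model maximal. If $s=0$, stop. Otherwise apply Proposition \ref{p:link} and repeat. If the process stops, it factors $\phi$ by Lemma \ref{l:end}.

Each link takes place at some $s>0$. By \eqref{eq:mu} and Proposition \ref{p:link}(1), the number $\mu$ never increases, and it is unchanged exactly when $\lambda$ is unchanged. A general fibre of a Mori fibre space is a terminal Fano variety. By (M5), we can therefore compute $\mu$ with a test curve such that $-K_X\cdot C\in\{1,\dots,\kappa\}$. Also, $kM_1\cdot C$ is a positive integer. Thus $\mu$ takes at most $\kappa^2k\mu_0$ values.

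Consider a maximal run of links which leave $\mu$ unchanged. During this run the divisor $\delta$ is fixed. For each model $X$ in the run, define
$$\Sigma(X)=\{\,F\text{ a prime divisor on }Y:\ F\text{ is exceptional over }X\text{ and }\ord_F\delta_X>0\,\}.$$
Since $Y\dto X$ contracts $\rho(Y)-\rho(X)$ divisors, this set has at most $\rho(Y)-1$ elements.

Let $F\in\Sigma(X^+)$. Then $F$ is not a component of $\delta$, and $\ord_F\delta_X>0$ by Proposition \ref{p:link}(2). So $F$ is exceptional over $X$, and we conclude that $\Sigma(X^+)\subset\Sigma(X)$. By Proposition \ref{p:link}(3), the inclusion is strict for links of type I or II. Hence the run contains at most $\rho(Y)-1$ links of these two types.

A link of type III lowers $\rho(X)$ by one. Only a link of type I raises it, also by one. As $1\le\rho(X)\le\rho(Y)$, the run contains at most $2(\rho(Y)-1)$ links of type III. Its links of type IV are small, by Proposition \ref{p:link}(4).

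We now check that the run is finite. By (2) and (4) of the proposition, consecutive small links produce pairwise distinct birational contractions of $Y$. By Lemma \ref{l:crepant}, these are weak log canonical models of the pairs $(Y,\Delta)$. The points $(s,t)$ lie on the fixed segment \eqref{eq:mu}, along which $\Delta$ is big. So there are finitely many of them by (M4).

The process therefore stops. Including the link which lowers $\mu$, each value of $\mu$ accounts for at most $3\rho(Y)$ links that are not small. For a Cremona transformation we have $\tau'=n+1$, so we can take $k=1$, and $\mu_0=d$.
\end{proof}

\section{The terminal model of the graph}\label{s:model}

We now look for a variety $Y$ with small Picard number. Put $c(n)=(12n+6)4^n$.

\begin{proposition}\label{p:picard}
Let $\Gamma$ be the normalization of an irreducible projective variety of dimension $n$ and degree $D\ge2$. Let $Y\to\Gamma$ be a projective birational morphism, with $Y$ terminal and $\Q$-factorial and with $K_Y$ nef over $\Gamma$. Then
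$$\rho(Y)\le(n+3)\,D^{c(n)-2}.$$
\end{proposition}

Such a $Y$ exists by (M3), applied to a resolution of $\Gamma$. We will identify its exceptional divisors with small lattice points in the cones of a toroidal model. That model is built one variable at a time.

\subsection{Adding one variable}

\begin{lemma}\label{l:step}
Let $U\subset B$ be a quasi-projective toroidal embedding, and let $g\in\mathcal O(B)[x]$ be monic and nonconstant. Let $P$ be the monic squarefree polynomial whose roots are those of $g$ and of all its nonconstant derivatives. Put $N=\deg P$, and assume that the discriminant of $P$ is invertible on $U$. Then there is a projective birational morphism $B^+\to B\times\A^1$ with the following properties.
\begin{enumerate}
\item The open set $U^+=(U\times\A^1)\setminus\{P=0\}$ is a toroidal embedding in $B^+$.
\item The number of strata of $B^+$ is at most $3N$ times that of $B$.
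\item If $y\in B^+$ lies over $b\in B$, then $v\in\sigma_y$ is determined by its image in $\sigma_b$ and by $v(P)$.
\item Every boundary divisor $E$ of $B^+$ is a component of $\{P=0\}$ or dominates a boundary divisor $E_0$ of $B$. In the second case, a nonzero $f\in\mathcal O(B)[x]$ with leading coefficient $f_0$ satisfies
$$\ord_Ef\le N^2\big(\ord_{E_0}f_0+\deg f\cdot\ord_{E_0}\operatorname{disc}P\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\widetilde B$ be the normalization of $B$ in a splitting field of $P$, and let $G$ be the Galois group. By \S\ref{ss:toroidal}, $\widetilde B$ is toroidal. The roots of $P$ form a set $R$ of regular functions on $\widetilde B$. Let $\widetilde B^+$ be the closure of the graph of all the functions
$$\frac{x-\alpha}{\beta-\alpha}:\ \widetilde B\times\A^1\dto\P^1\qquad(\alpha\ne\beta\text{ in }R),$$
and put $B^+=\widetilde B^+/G$. We work near a point $\tilde b\in\widetilde B$, with cone $\sigma$.

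\smallskip
\emph{The tree of discs.}
Each difference of two roots is a unit times a monomial. The three differences formed from three roots have sum zero. So, for every $v\in\sigma$, the least of their three values is attained at least twice. These values are linear in $v$. It follows that two of the three monomials are equal and divide the third. In particular, for fixed $\alpha$ the ideals $(\beta-\alpha)$ form a chain.

A \emph{disc} is a pair $(I,m)$ obtained as follows. Choose $\alpha\in R$, let $m$ be either $1$ or the monomial of a difference $\beta-\alpha$, and put
$$I=\{\gamma\in R:\ m\text{ divides }\gamma-\alpha\}.$$
The discs form a tree with root $(R,1)$. Every disc other than the root separates at least two of its roots, so there are at most $N$ discs. To each disc we attach the coordinate $z=(x-\alpha)/m$, for some $\alpha\in I$.

If $(I',m')$ is a child of $(I,m)$ and we take $\alpha\in I'$, the two coordinates satisfy $z=(m'/m)z'$. Here $m'/m$ vanishes at $\tilde b$. These relations define $\widetilde B^+$ locally. The fibre over $\tilde b$ is a tree of lines, one for each disc, in which the line of the root is affine. The sections $x=\beta$, for $\beta\in R$, meet it at distinct smooth points.

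Near a smooth point of the fibre, $\widetilde B^+$ is $\widetilde B\times\A^1$ with coordinate $z$. Near a node, it is given in $\widetilde B\times\A^2$ by
\begin{equation}\label{eq:node}
zw=\frac{m'}m,\qquad z=\frac{x-\alpha}m,\qquad w=\frac{m'}{x-\alpha}\qquad(\alpha\in I').
\end{equation}
Thus $\widetilde B^+$ is toroidal. Its boundary consists of the sections and the preimage of the boundary of $\widetilde B$.

\smallskip
\emph{Each disc has a distinguished root.}
Given $(I,m)$, let $j$ be the largest integer such that the nonconstant derivative $g^{(j)}$ has a root in $I$. We claim that this root $\alpha_I$ is unique. Choose $\alpha\in I$ and $v$ in the interior of $\sigma$. Then $I$ is the set of $\gamma\in R$ with $v(\gamma-\alpha)\ge v(m)$.

Scale $g^{(j)}(\alpha+mz)$ so that the least value of its coefficients is $0$, and reduce it to the residue field of $v$. The degree of the reduction is the number of roots of $g^{(j)}$ in $I$, counted with multiplicity. The residue field has characteristic zero. So if this degree were at least two, the reduction of the derivative would be nonconstant, and $g^{(j+1)}$ would have a root in $I$. This proves the claim. In particular, an element of $G$ which fixes $\tilde b$ and preserves the disc also fixes $\alpha_I$.

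\smallskip
\emph{Proof of (1).}
Let $\tilde y$ be a point over $\tilde b$, with stabilizer $G_{\tilde y}$. This group multiplies each monomial at $\tilde b$ by a character and fixes the polydisc coordinates. It preserves each disc whose line contains $\tilde y$, because it cannot exchange a parent with a child. There are three kinds of points.
\begin{itemize}
\item If $\tilde y$ is a node, take $\alpha=\alpha_{I'}$ in \eqref{eq:node}. Then $G_{\tilde y}$ acts on $z$ and $w$ by characters.
\item If $\tilde y$ lies on the section $x=\beta$, then $\beta$ is fixed. So $G_{\tilde y}$ acts by a character on the local equation $(x-\beta)/m$ of the section.
\item Otherwise, $G_{\tilde y}$ acts by a character on $z=(x-\alpha_I)/m$. The point $z=0$ of this line is a node or lies on a section, so $z(\tilde y)\ne0$. Hence the character is trivial, and $z-z(\tilde y)$ is an invariant coordinate.
\end{itemize}
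In each case $G_{\tilde y}$ acts through the torus of a toroidal chart. The quotient is therefore toroidal, with the same cone.

\smallskip
\emph{Proof of (2).}
The tree is locally constant along a stratum of $\widetilde B$. So each stratum of $B^+$ maps onto a stratum of $B$. A fibre of $\widetilde B^+\to\widetilde B$ has at most $N$ lines, at most $N$ nodes, and $N$ points on the sections. This gives (2).

\smallskip
\emph{Proof of (3).}
At a point of the third kind, the cone is $\sigma$. At the other points, $v$ is determined by its image in $\sigma$ together with $v(x-\beta)$ or $v(x-\alpha_{I'})$. Up to a unit and a monomial of $\widetilde B$, the function $P$ equals $x-\beta$ near the section, and $(x-\alpha_{I'})^{|I'|}$ near the node. This gives (3).

\smallskip
\emph{Proof of (4).}
The fibres of $B^+\to B$ are curves, which gives the first sentence. Let $E$ dominate $E_0$. Then $E$ is the image of a line of the tree over a divisor of $\widetilde B$. So $\ord_E$ is a multiple of the valuation
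$$\nu\Big(\sum_jc_j(x-\alpha)^j\Big)=\min_j\big(\nu_0(c_j)+jr\big).$$
Here $\nu_0$ is a $\Q$-valued extension of $\ord_{E_0}$, and either $r=0$ or $r=\nu_0(\beta-\alpha)$, for suitable roots $\alpha,\beta$. The values of $\nu$ on $\C(B)(x)$ lie in the value group of $\C(B)(\alpha,\beta)$, a field of degree at most $N^2$ over $\C(B)$. Thus $\ord_E=e\nu$ with $e\le N^2$. Finally, $\nu(f)\le\nu_0(f_0)+r\deg f$ and $0\le r\le\nu_0(\operatorname{disc}P)$.
\end{proof}

\subsection{Toroidal models of affine space}

\begin{lemma}\label{l:tower}
Let $g\in\C[x_1,\dots,x_n]$ be nonzero of degree at most $d$, where $d\ge2$ and $n\ge0$. Put $Q=d^{\,3(4^n-1)}$. There are a dense open set $U\subset\{g\ne0\}$ and a toroidal embedding $U\subset B$, with $B$ projective over $\A^n$, such that:
\begin{enumerate}
\item $B$ has at most $Q$ strata;
\item $\ord_Ef\le Q\deg f$ for every boundary divisor $E$ and every nonzero polynomial $f$;
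\item there are polynomials $P_1,\dots,P_n$ of degree at most $Q$, invertible on $U$, such that the map $v\mapsto(v(P_1),\dots,v(P_n))$ is injective on each cone $\sigma_b$;
\item the total cohomology of a $\Q$-local system of rank $e$ on $U$ has dimension at most $eQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. After multiplying $g$ by linear forms and changing coordinates, we may assume that $g$ has total degree $d$ and is monic of degree $d$ in $x_n$. Let $P_n$ be the polynomial $P$ of Lemma \ref{l:step} for the variable $x_n$. Its total degree is $N\le d^2$, and its discriminant has degree at most $d^4$.

Apply the induction hypothesis to this discriminant, with $d^4$ in place of $d$, and then apply Lemma \ref{l:step}. The bound in (1) is multiplied by at most $3N$, and the bound in (2) by at most $N^2(1+d^4)$. Property (3) follows from Lemma \ref{l:step}(3). The new open set is a topological fibre bundle over the old one, with fibre $\C$ minus $N$ points. By the Leray spectral sequence, the bound in (4) is multiplied by at most $N+1$. All these factors are at most $d^9$, and $9+4\cdot3(4^{n-1}-1)=3(4^n-1)$.
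\end{proof}

\subsection{The exceptional divisors of $Y$}

\begin{proof}[Proof of Proposition \ref{p:picard}]
A general linear projection gives a finite map $\Gamma\to\P^n$ of degree $D$. It is \'etale outside a discriminant hypersurface of degree at most $D^2$.

Fix one of the $n+1$ standard charts $\A^n\subset\P^n$, and let $\Gamma^\circ\subset\Gamma$ be its preimage, which is affine. Apply Lemma \ref{l:tower} to the discriminant with $d=D^2$, so that $Q=D^{6(4^n-1)}$. Let $W\subset\Gamma^\circ$ be the preimage of $U$, and let $Z$ be the normalization of $B$ in $\C(\Gamma)$.

Then $W$ is smooth, $W\subset Z$ is toroidal, and $Z\to\Gamma^\circ$ is proper and birational. The variety $Z$ has at most $DQ$ strata. The $P_i$ separate the points of each of its cones, and they vanish to order at most $DQ^2$ along each of its boundary divisors.

Let $E$ be a prime divisor of $Y$ whose centre meets $\Gamma^\circ$. By (M3), $K_Y$ is semiample over $\Gamma$. So there is an $m$-canonical form $\omega$, for some $m>0$, which is regular on the part of $Y$ over $\Gamma^\circ$ and has $\ord_E\omega=0$. Since $Y$ is terminal, $\omega$ is regular on every smooth modification of an open subset of $\Gamma^\circ$.

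Such a form vanishes along each exceptional divisor whose centre meets the smooth locus of $\Gamma^\circ$. Hence $Y\to\Gamma$ has no exceptional divisor over $W$. As $W$ is smooth, the map is an isomorphism over $W$.

Assume now that the centre of $E$ does not meet $W$. Work in a toroidal chart at a point $z$ of the centre of $E$ on $Z$. The orders of the monomials along a branch of $E$ over this chart define a nonzero lattice point $v\in\sigma_z$. Write $\omega=f\eta^m$, where $\eta$ generates the logarithmic $n$-forms and $f$ is holomorphic.

The form $\eta$ has a simple pole along each toric divisor over the chart. Since $\omega$ is regular there, we have $u(f)\ge m$ for every nonzero lattice point $u\in\sigma_z$. Put $a=a(E,Z,Z\setminus W)\ge-1$. Then
$$0=\ord_E\omega=\ord_Ef+ma\ \ge\ v(f)+ma\ \ge\ m(1+a).$$
It follows that $a=-1$ and $v(f)=m$. Therefore the centre of $E$ is the closure of a stratum, and $E$ is the divisor given by $v$.

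Write $v=\sum_j\ell_ju_j$ with $\ell_j\ge0$, where the $u_j$ are the primitive generators of the rays of $\sigma_z$. The function $u\mapsto u(f)$ is a minimum of linear functions, so
$$m=v(f)\ge\sum_j\ell_j\,u_j(f)\ge m\sum_j\ell_j .$$
Thus $\sum_j\ell_j\le1$, and the integers $v(P_i)$ lie between $0$ and $DQ^2$. We may take for $z$ a point fixed in advance in each stratum. Then $E$ is determined by its stratum and by these $n$ integers. Hence the number of such divisors $E$ is at most
$$\Lambda=DQ\,(DQ^2+1)^n\le D^{c(n)-2}.$$

Finally, let $W$ be the open set obtained from the first chart. A divisor of $Y$ in the complement of $W$ is either counted above for one of the $n+1$ charts, or it is one of the at most $D$ divisors of $\Gamma$ over the hyperplane at infinity. So there are at most $(n+2)\Lambda$ of them. By Lemma \ref{l:tower}(4), we also have $b_2(W)\le DQ\le\Lambda$.

Take a resolution $V\to Y$ which is an isomorphism over $W$. It has $\rho(V)-\rho(Y)$ exceptional divisors. The kernel of $H^2(V,\Q)\to H^2(W,\Q)$ is spanned by the divisors in $V\setminus W$. Therefore
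$$\rho(V)\le b_2(W)+(n+2)\Lambda+\rho(V)-\rho(Y),$$
which gives $\rho(Y)\le(n+3)\Lambda$.
\end{proof}

\section{The length of a Sarkisov factorization}\label{s:main}

We can now bound the number of links in terms of the degree alone.

\begin{theorem}\label{t:main}
For every $n\ge2$ there is a constant $C(n)$ with the following property. Every birational map of degree $D$ between polarized Mori fibre spaces of dimension $n$ is a composition of Sarkisov links, of which at most
$$C(n)\,D^{(12n+6)4^n}$$
are not small. If $n\le3$, this bounds the total number of links.
\end{theorem}

\begin{proof}
Take $Y$ as in Proposition \ref{p:picard}, for the normalized graph $\Gamma$. By Theorem \ref{t:count}, it remains to bound $k$ and $\mu_0$.

Let $e'$ be the dimension of a general fibre of $X'/S'$, and let $C'$ be a general complete intersection of class $H'^{\,e'-1}A'^{\,n-e'}$. It is a union of curves in general fibres, and it lies in the smooth locus of $X'$. Hence $\tau'=(-K_{X'}\cdot C')/(H'\cdot C')$ is a quotient of integers, and we can take $k=H'\cdot C'\le D$. We also have $\tau'\le2n$ by (M1).

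Define a curve $C$ on $X_0$ in the same way from $H$ and $A$. Then $-K_{X_0}\cdot C\ge1$. Since $H,A,H',A'$ are nef on $\Gamma$, we obtain
$$\mu_0\le M_1\cdot C\le(2n+1)(H'+A')\cdot C\le(2n+1)D .$$
The theorem follows with $C(n)=3(2n+1)(n+3)\kappa(n)^2$.
\end{proof}

\begin{corollary}\label{c:cremona}
Let $\phi$ be a Cremona transformation of $\P^n$ given by forms of degree $d$, or a birational map $(\P^1)^n\dto\P^n$ given by forms of degree at most $d$ in each factor. Then $\phi$ has a Sarkisov factorization with at most $C'(n)\,d^{\,n\,c(n)}$ links that are not small, where $C'(n)$ depends only on $n$. For $n=3$, the total number of links is bounded by a polynomial in $d$.
\end{corollary}

\begin{proof}
We regard $\P^n$ as a Mori fibre space over a point, and $(\P^1)^n$ as one over $(\P^1)^{n-1}$. We use the standard and Segre polarizations. On $\Gamma$, the class $(d+2)H-(H+A+H')$ is effective. Comparing volumes gives $D\le(d+2)^nH^n\le n!\,(d+2)^n$, and Theorem \ref{t:main} applies.
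\end{proof}

\begin{example}\label{e:lower}
The Cremona transformation
$$(x_1,\dots,x_n)\longmapsto\Big(x_1,\dots,x_{n-1},\ x_n\prod_{j=1}^{d-1}(x_1-j)\Big)$$
is given by forms of degree $d$, and it contracts the $d-1$ hyperplanes $x_1=j$. A link contracts at most one divisor, and a small link contracts none. So every factorization of this map has at least $d-1$ links that are not small. No bound in Corollary \ref{c:cremona} can therefore be sublinear in $d$.
\end{example}

\begin{remark}
We have not tried to optimize the exponent. Its size comes from Proposition \ref{p:picard}, and by Theorem \ref{t:count} any better estimate of $\rho(Y)$ improves it directly. For $n\ge4$, a polynomial bound for the small links would require control of the length of certain sequences of flips of the bases. The argument given here proves only that those sequences are finite.
\end{remark}

\end{document}
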